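# The sharp rate of Gaussian universality for polynomials of high-dimensional data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, the largest Kolmogorov distance between a multilinear polynomial of independent random vectors and the same polynomial of Gaussian vectors. For degree $m\ge2$, moment order $\nu\in(2,3]$ and Lyapunov ratio at most $L$, it is $\min\{1,\sqrt m\,L^{1/(\nu m)}\}$, whatever the dimension. This improves the bound $mL^{1/(\nu m+1)}$ of Mossel, O'Donnell and Oleszkiewicz and of Huang, Austern and Orbanz, and closes the gap left by the latter's lower bound. For light-tailed inputs with vanishing third moments, including Rademacher variables, we also find the optimal power of the maximal influence $\tau$: the worst-case error is $\tau^{1/(2m)}$ up to a logarithmic factor. Along the way we reduce the factor $m$ in the Gaussian Carbery–Wright inequality to the optimal $\sqrt m$.

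## 1 Introduction

Let $X_1,\dots,X_n$ be independent random vectors, and let $Z_1,\dots,Z_n$ be independent Gaussian vectors with the same means and covariances. A statistic $q$ is universal if $q(X_1,\dots,X_n)$ and $q(Z_1,\dots,Z_n)$ have nearly the same law. Low-degree polynomials in which no argument has much influence are the basic examples. They include U-statistics and the Taylor approximations of many estimators.

For multilinear polynomials of degree $m$, Huang, Austern and Orbanz [8] bound the Kolmogorov distance by $CmL^{1/(\nu m+1)}$, where $L$ is a Lyapunov ratio of order $\nu$. For even $m$ they construct examples with error of order at least $L^{1/(\nu m)}$. The two bounds differ both in the exponent and in their dependence on the degree, which leaves the following question.

> *What is the worst-case error of Gaussian universality for polynomials of degree $m$?*

Our main results are:

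1. The upper bound $C\sqrt m\,L^{1/(\nu m)}$, under the hypotheses of [8] (Theorem 1).
2. A matching lower bound for every $m\ge2$, odd or even (Theorem 3).
3. For light-tailed data with vanishing third moments, a bound in terms of the maximal influence $\tau$ with the optimal exponent $1/(2m)$ (Theorem 4).

They have the following consequences.

- **Degree dependence.** At a given Lyapunov ratio, universality breaks down when $m\log m$ reaches $(2/\nu)\log(1/L)$. The factor $\log m$ is therefore necessary.
- **U-statistics.** Under a bounded moment ratio, the error is $O(\sqrt m\,n^{-(\nu-2)/(2\nu m)})$ in any dimension. For $m=2$ and $\nu=3$ this is $n^{-1/12}$, with no eigenvalue condition.
- **Boolean polynomials.** The exponent $1/(4m+1)$ in the invariance principle for Rademacher inputs can be raised to $1/(2m)$, at the cost of a logarithmic factor, and no further.

### 1.1 Related work

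*Invariance principles.* The subject goes back to Rotar' [16]. Mossel, O'Donnell and Oleszkiewicz [13] obtained the exponent $1/(\nu m+1)$ for scalar inputs, and [8] extended it to vectors. For Rademacher inputs the same argument gives $O(m\tau^{1/(4m+1)})$ [14, Chapter 11]. Kane [11] obtains better rates under a stronger notion of regularity. Total variation bounds under a Doeblin condition appear in [1, 12].

*Degree two.* Götze and Tikhomirov [6] give optimal bounds for quadratic forms in i.i.d. scalars. For U-statistics of degree two, Yanushkevichiene [18] obtains $n^{-1/12}$ with a constant depending on the spectrum, and [9] obtains $n^{-1/14}$ without this dependence. See [5] for a recent discussion.

*Lower bounds.* Adding a small non-Gaussian term to a power of a Gaussian is the idea behind the even-degree examples in [11] and [8], the latter building on Senatov [17]. We use the same idea, with a test interval that also handles odd degrees and gives the sharp dependence on $m$.

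*Techniques.* Smoothing by the Gaussians that have not yet been replaced is familiar from Bolthausen [3]. Bounding a concentration function by the distance under study goes back to Bergström [2]. Rotating a pair of Gaussian vectors, and comparing a polynomial with its derivatives, are ideas used by Kane [11].

## 2 Main results

Throughout, $m\ge2$ and $\nu\in(2,3]$. The vectors $X_i\in\mathbb R^d$ are independent with finite $\nu$-th moments, and the Gaussian surrogates $Z_i$ are independent of them. The polynomial $q:\mathbb R^{nd}\to\mathbb R$ has degree at most $m$ and is *multilinear*, meaning affine in each vector argument. We assume $\sigma^2=\operatorname{Var}q(X)>0$.

We write $d_K$ for the Kolmogorov distance and $\|\cdot\|_r$ for the $L_r$ norm. The letters $c,C$ denote positive absolute constants. Put
$$D_iq(x)=\langle\nabla_iq(x),x_i-\mathbb EX_i\rangle,\qquad V^i=(X_1,\dots,X_i,Z_{i+1},\dots,Z_n).$$
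The influences of [8] are $M_{\nu;i}=\|D_iq(V^i)\|_\nu$. The Lyapunov ratio and the maximal influence are
$$L_\nu=\sigma^{-\nu}\sum_{i}M_{\nu;i}^\nu,\qquad \tau=\sigma^{-2}\max_i\|D_iq(X)\|_2^2 .$$

### 2.1 Universality of multilinear polynomials

**Theorem 1 (Sharp upper bound).** *For all $n,d,m,\nu$ as above and all $t\in\mathbb R$,*
$$\Big|\mathbb P\Big(\frac{q(X)-\mathbb Eq(X)}\sigma\le t\Big)-\mathbb P\Big(\frac{q(Z)-\mathbb Eq(X)}\sigma\le t\Big)\Big|\le C\sqrt m\,\Big(\frac{L_\nu}{(1+t^2)^{\nu/2}}\Big)^{\frac1{\nu m}} .$$

Theorem 1 of [8] is the same statement with $m$ in place of $\sqrt m$ and exponent $1/(\nu m+1)$.

To see where the gain comes from, smooth the indicator at scale $\delta$. The usual argument pays $\delta^{1/m}$ for the smoothing and $L_\nu\delta^{-\nu}$ for the replacements. But the replacement error arises mainly near the threshold, which suggests a further factor $\delta^{1/m}$. The difficulty is that the influences have only $\nu$ moments and may concentrate on that event. We deal with this by replacing the vectors in a random order and letting $\delta$ grow with the influence observed so far.

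The factor $\sqrt m$ comes from the next inequality. The usual $L_2$ form of the Carbery–Wright inequality [4] has the factor $m$ instead. The polynomial $x^m$ shows that $\sqrt m$ is optimal.

**Proposition 2 (Gaussian small balls).** *If $f\neq0$ is a real polynomial of degree at most $m$ and $Z$ is a standard Gaussian vector, then for all $\delta>0$,*
$$\mathbb P(|f(Z)|\le\delta)\le C\sqrt m\,(\delta/\|f(Z)\|_2)^{1/m}.$$

### 2.2 Matching lower bound and dependence on the degree

**Theorem 3 (Lower bound).** *For every $m\ge2$, $\nu\in(2,3]$ and $\lambda\in(0,1]$, there is a multilinear polynomial $q$ of degree $m$ in i.i.d. Rademacher variables with $L_\nu\le\lambda^\nu$, $\tau\le\lambda^2$ and*
$$d_K(q(X),q(Z))\ge c\min\{1,\sqrt m\,\lambda^{1/m}\}.$$

Theorems 1 and 3 answer the question of the introduction. For $0<L\le1$, taking the supremum over all $n$, $d$, data laws and multilinear polynomials of degree at most $m$,
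$$\sup_{L_\nu\le L}d_K(q(X),q(Z))\asymp\min\{1,\sqrt m\,L^{1/(\nu m)}\},$$
with absolute constants. In particular, universality holds uniformly over this class if and only if
$$\frac{2}{\nu m}\log\frac1L-\log m\to\infty .$$
The restriction $m\ge2$ is needed, since the Berry–Esseen theorem gives $CL_\nu$ for linear statistics.

### 2.3 Light-tailed data and the maximal influence

When all moments are available, the natural parameter is $\tau$.

**Assumption 1.** There is $K\ge1$ such that $\|\langle u,X_i-\mathbb EX_i\rangle\|_r\le Kr\,\|\langle u,X_i-\mathbb EX_i\rangle\|_2$ for all $i$, all $u\in\mathbb R^d$ and all $r\ge2$.

Let $\mathcal Q(\delta)=\sup_t\mathbb P(|q(Z)-t|\le\delta\sigma)$.

**Theorem 4 (Maximal influence).** *Suppose Assumption 1 holds. Put $\alpha=1/2$ if $\mathbb E(X_i-\mathbb EX_i)^{\otimes3}=0$ for all $i$, and $\alpha=1/3$ otherwise. Then*
$$d_K(q(X),q(Z))\le C\,\mathcal Q\Big(\big(CK\log(e/\tau)\big)^{14m}\,\tau^{\alpha}\Big).$$
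*Consequently,*
$$d_K(q(X),q(Z))\le C\big(K\log(e/\tau)\big)^{15}\,\tau^{\alpha/m}.$$

For Rademacher inputs the bound is $\tau^{1/(2m)}$ up to a logarithmic factor, and Theorem 3 shows that this exponent is optimal. The first inequality also adapts to the polynomial. If $m$ is fixed, $\alpha=1/2$ and $q(Z)/\sigma$ has a bounded density, it gives the Berry–Esseen order $\sqrt\tau$ up to logarithms.

Theorem 4 leaves two points open. We do not know whether the logarithm can be removed. For skewed inputs, we only show that the optimal exponent lies between $1/(3m)$ and $1/(2m)$.

## 3 Applications

### 3.1 Approximately polynomial functions

The next result strengthens the variance domination theorem [8, Theorem 2].

**Corollary 5.** *Let $f$ be measurable and $\Delta=\|f(X)-q(X)\|_2/\sigma$. Then*
$$d_K(f(X),q(Z))\le C\sqrt m\,\big(\Delta^{2/(2m+1)}+L_\nu^{1/(\nu m)}\big).$$

*Proof.* By Chebyshev's inequality, the left side is at most $d_K(q(X),q(Z))+\mathcal Q(r)+\Delta^2/r^2$ for every $r>0$. Take $r=\Delta^{2m/(2m+1)}$ and apply Theorem 1 and Proposition 2. ∎

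### 3.2 U-statistics of high-dimensional data

Let the $X_i$ be i.i.d. and centred, and let
$$q(x)=\sum_{k=1}^m\ \sum_{i_1<\dots<i_k}u_k(x_{i_1},\dots,x_{i_k}),$$
where $u_k$ is a symmetric $k$-linear form. Every centred U-statistic with a finite-rank kernel has this form, with feature vectors as data. Put
$$\beta^2=\sigma^{-2}\sum_{k=1}^m\binom nk\|u_k(X_1,\dots,X_k)\|_\nu^2 .$$

**Corollary 6.** $d_K(q(X),q(Z))\le C\sqrt m\,\beta^{1/m}\,n^{-(\nu-2)/(2\nu m)}$.

*Proof.* Inequality (T5) in the appendix gives
$$\|D_iq(X)\|_\nu^2\le2^m\sum_k\binom{n-1}{k-1}\|u_k\|_\nu^2\le2^m\frac mn\,\beta^2\sigma^2.$$
By Lemma 8(i), $L_\nu\le C^m\beta^\nu n^{1-\nu/2}$. Apply Theorem 1. ∎

This is the power of $n$ in the lower bound of [8, Section 2.4].

# Appendices

Appendix A proves the Gaussian estimates. Appendices B, C and D prove Theorems 1, 3 and 4.

After an affine change of each argument, we assume that each $X_i$ is centred with identity covariance, in a dimension that may depend on $i$. Then $Z$ is standard Gaussian. On multilinear polynomials, $D_i=I-\mathbb E_i$, where $\mathbb E_i$ integrates out the $i$-th argument. The second moment of such a polynomial does not change when some of the $X_i$ are replaced by $Z_i$, even conditionally on the other arguments.

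We use the following known results. In (T1) and (T3), $f$ is a polynomial of degree at most $m$.

- **(T1) Hypercontractivity.** $\|f(Z)\|_r\le(r-1)^{m/2}\|f(Z)\|_2$ for $r\ge2$.
- **(T2) Gaussian concentration.** If $F$ is $b$-Lipschitz, then $\mathbb Ee^{\lambda(F(Z)-\mathbb EF(Z))}\le e^{\lambda^2b^2/2}$ for all real $\lambda$.
- **(T3) Carbery–Wright** [4, Theorem 8, with moment parameter 1]. $\mathbb E|f(Z)|^{1/m}\cdot\mathbb P(|f(Z)|\le\delta)\le C\delta^{1/m}$.
- **(T4) Janson** [10]; see also [7]. If $g$ is a holomorphic polynomial, $\zeta$ is a standard complex Gaussian vector and $0<p\le r<\infty$, then $\|g(\sqrt{p/r}\,\zeta)\|_r\le\|g(\zeta)\|_p$.
- **(T5) Rio** [15]. If $r\ge2$ and $\mathbb E[V\mid U]=0$, then $\|U+V\|_r^2\le\|U\|_r^2+(r-1)\|V\|_r^2$. By iteration, the Hoeffding components $f_S$ of a function of independent variables satisfy $\|f\|_r^2\le\sum_S(r-1)^{|S|}\|f_S\|_r^2$.

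## A Proof of Proposition 2 and two further Gaussian estimates

For a real polynomial $f\ne0$ of degree at most $m$, define
$$\mathcal N(x)^2=\sum_{\gamma}\frac{(\partial^\gamma f(x))^2}{\gamma!}=\mathbb E|f(x+\zeta)|^2>0,$$
where the sum runs over multi-indices. We have
$$|\nabla\mathcal N|^2\le\sum_{j,\gamma}\frac{(\partial^{\gamma+e_j}f)^2}{\gamma!}=\sum_\gamma|\gamma|\frac{(\partial^\gamma f)^2}{\gamma!}\le m\mathcal N^2,$$
so $\log\mathcal N$ is $\sqrt m$-Lipschitz. For $0\le s\le1$ put $\mathcal N_s=\mathcal N(\sqrt sZ)$. By (T2) with $\lambda=2$, $\mathbb E\log\mathcal N_s\ge\log\|\mathcal N_s\|_2-m$. Jensen's inequality and (T2) with $\lambda=-12/m$ now give
$$\mathbb E\mathcal N_s^{1/m}\ge e^{-1}\|\mathcal N_s\|_2^{1/m},\qquad\|\mathcal N_s^{-1/m}\|_{12}\le C\|\mathcal N_s\|_2^{-1/m}.\tag{1}$$

*Proof of Proposition 2.* Let $Z'$ be an independent copy of $Z$, and set
$$T(w)=w^mf\Big(\frac{w+w^{-1}}2Z+\frac{w-w^{-1}}{2i}Z'\Big).$$
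This is a polynomial in $w\in\mathbb C$, so $|T|^{1/m}$ is subharmonic. For each $w$ on the unit circle, $|T(w)|$ has the law of $|f(Z)|$.

At $w_0=\sqrt{3/2}-\sqrt{1/2}\in(0,1)$, the argument of $f$ is $\sqrt{3/2}\,Z+i\sqrt{1/2}\,Z'$. This has the law of $Z+\zeta$, with $\zeta$ independent of $Z$. Bounding $|T(w_0)|^{1/m}$ by its Poisson integral and taking expectations gives
$$\mathbb E|f(Z+\zeta)|^{1/m}\le C\,\mathbb E|f(Z)|^{1/m}.$$

Next apply (T4) to $g=f(x+\cdot)$ with $p=1/m$ and $r=2$. Since monomials in $\zeta$ are orthogonal,
$$\mathbb E|f(x+\zeta)|^{1/m}\ge\|g(\zeta/\sqrt{2m})\|_2^{1/m}\ge(2m)^{-1/2}\mathcal N(x)^{1/m}.$$
Integrate over $x=Z$, and use (1) together with $\mathcal N\ge|f|$. We obtain $\mathbb E|f(Z)|^{1/m}\ge cm^{-1/2}\|f(Z)\|_2^{1/m}$, and (T3) finishes the proof. ∎

**Lemma 7.** *Let $f\neq0$ be multilinear of degree at most $m$, and write $\|f\|_2=\|f(Z)\|_2$.*

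*(i) For $0<p\le1$, the variable $\Pi=\mathbb P\big(|f(\sqrt{1-p}\,Z+\sqrt p\,Z')|\le\delta\mid Z\big)$ satisfies*
$$\|\Pi\|_{12}\le C\sqrt{m/p}\,(\delta/\|f\|_2)^{1/m}.$$

*(ii) For every polynomial $g$ of degree at most $m$,*
$$\mathbb E\big[|g(Z)|^\nu\,\mathbb I\{|f(Z)|\le\delta\}\big]\le C^m\|g(Z)\|_2^\nu\,\min\{1,(\delta/\|f\|_2)^{1/m}\}.$$

*Proof.* (i) No coordinate appears squared in $f$. Hence $\mathbb Ef(x+\sqrt pZ')^2=\sum_\gamma p^{|\gamma|}(\partial^\gamma f(x))^2$, which lies between $p^m\mathcal N(x)^2$ and $\mathcal N(x)^2$. The lower bound and Proposition 2 give $\Pi\le C\sqrt{m/p}\,(\delta/\mathcal N_{1-p})^{1/m}$. The upper bound gives $\|\mathcal N_{1-p}\|_2\ge\|f\|_2$. Now apply (1).

(ii) The bound by $C^m\|g\|_2^\nu$ follows from (T1). For the other bound, write $Z=(m+1)^{-1/2}\sum_{l=0}^mZ^l$ with independent standard Gaussian vectors $Z^l$. Let $E^l$ integrate out $Z^l$. Each monomial of $g$ misses some $Z^l$, so $\prod_l(I-E^l)g=0$. Therefore
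$$g=\sum_{l=0}^mg_l,\qquad g_l=E^l\prod_{k<l}(I-E^k)\,g .$$
Each $g_l$ has degree at most $m$, does not depend on $Z^l$, and satisfies $\|g_l\|_2\le\|g\|_2$. Let $\Pi_l$ be the conditional probability of $\{|f|\le\delta\}$ given $(Z^k)_{k\ne l}$. The left side of (ii) is at most
$$(m+1)^2\sum_l\mathbb E[|g_l|^\nu\Pi_l]\le(m+1)^2\sum_l\|g_l\|_{2\nu}^\nu\|\Pi_l\|_2 .$$
Apply (T1), and part (i) with $p=1/(m+1)$. ∎

## B Proof of Theorem 1: The sharp upper bound

Put $\varepsilon^\nu=\sum_i\mathbb E|D_iq(X)|^\nu$. We shall repeatedly use that, for a fixed vector $g$,
$$\mathbb E|\langle g,Z_i\rangle|^\nu\le C|g|^\nu\le C\,\mathbb E|\langle g,X_i\rangle|^\nu.\tag{2}$$

### B.1 Comparison of influences

**Lemma 8.** *(i) If $W$ is obtained from $X$ by replacing a fixed set of vectors $X_j$, $j\ne i$, by $Z_j$, then $\mathbb E|D_iq(W)|^\nu\le C^m\,\mathbb E|D_iq(X)|^\nu$.*

*(ii) $\varepsilon^\nu\le C^m\sum_iM_{\nu;i}^\nu$.*

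*Proof.* (i) Condition on the vectors that are kept. By (T1), the conditional $L_\nu$ norm of $D_iq(W)$ is at most $2^{m/2}$ times its conditional $L_2$ norm. The latter equals the conditional $L_2$ norm of $D_iq(X)$, which is at most the conditional $L_\nu$ norm of $D_iq(X)$.

(ii) We first show that a multilinear polynomial $f$ of degree at most $m$ in any independent centred vectors satisfies
$$\sum_i\|D_if\|_\nu^\nu\le C^m\|f\|_\nu^\nu.\tag{3}$$
Let $T_\rho=\prod_i(\mathbb E_i+\rho(I-\mathbb E_i))$. The map $F\mapsto((I-\mathbb E_i)T_{1/2}F)_i$ has norm at most $1$ from $L_2$ to $\ell_2(L_2)$, because $k4^{-k}\le1$. It has norm at most $2$ from $L_\infty$ to $\ell_\infty(L_\infty)$. By the Riesz–Thorin theorem applied to $F=T_2f$, the left side of (3) is at most $C\|T_2f\|_\nu^\nu$.

The map $\rho\mapsto T_\rho f$ is an $L_\nu$-valued polynomial of degree at most $m$, bounded in norm by $\|f\|_\nu$ on $[0,1]$. Apply Chebyshev's extremal inequality for polynomials after composing with a norming functional. This gives $\|T_2f\|_\nu\le6^m\|f\|_\nu$ and proves (3).

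The second derivative of $|x|^\nu$ is $(\nu-2)$-Hölder with constant at most $6$. For $j>i$, a second-order Taylor expansion in the $j$-th argument and (2) therefore give
$$\mathbb E|D_iq(V^j)|^\nu-\mathbb E|D_iq(V^{j-1})|^\nu\le C\,\mathbb E|D_iD_jq(V^j)|^\nu .$$
Sum over $j>i$ and over $i$. Then apply (3) to $f=D_jq(V^j)$ for each $j$. ∎

### B.2 A random set of unrevealed vectors retains enough norm

**Lemma 9.** *Suppose $\|q(X)\|_2=1$. Let the random set $G$, independent of $X$, contain each index independently with probability $1-p$. Put $N^2=\mathbb E[q(X)^2\mid G,X_G]$. Then for $\delta\ge\varepsilon$,*
$$\big\|\min\{1,(\delta/N)^{1/m}\}\big\|_{5/2}\le C^mp^{-1/2}\delta^{1/m}.$$

*Proof.* Let $X^1,\dots,X^{12}$ agree with $X$ on $G$ and be resampled independently off $G$. Conditional independence and Chebyshev's inequality give
$$\mathbb P(N\le v)\le(4/3)^{12}\,\mathbb P\big(\max_l|q(X^l)|\le2v\big).$$
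The vectors $(X_i^1,\dots,X_i^{12})$ are independent over $i$. Their Gaussian surrogates are $(\sqrt{1-p}\,Z_i+\sqrt p\,Z_i^l)_{l\le12}$, with independent standard $Z^l$.

Replace these vectors one at a time in $\mathbb E\prod_l\chi(q(X^l)/v)$, where $\chi$ is a fixed smooth function between the indicators of $[-2,2]$ and $[-3,3]$. Taylor terms up to order two cancel. For each $l$, the $l$-th component of a hybrid has the law of the corresponding $V^i$. By (2) and Lemma 8(i), the remainders therefore sum to at most $C^m(\varepsilon/v)^\nu$. Lemma 7(i) bounds the Gaussian expectation, and we get
$$\mathbb P(N\le v)\le C^m\big[(v^{1/m}p^{-1/2})^{12}+(\varepsilon/v)^\nu\big].$$

Let $u\ge\varepsilon$ and $z=u^{1/m}p^{-1/2}$. If $z\le1$, take $v=uz^{-3/2}\ge u$. Then $(\varepsilon/v)^\nu\le z^3$, and $v^{1/m}p^{-1/2}=z^{1-3/(2m)}\le z^{1/4}$ because $m\ge2$. So in all cases $\mathbb P(N\le u)\le C^m\min\{1,z^3\}$.

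With $z_0=\delta^{1/m}p^{-1/2}$, the $5/2$-th moment in the statement is thus at most
$$\int_0^1\tfrac52r^{3/2}\,\mathbb P(N\le\delta r^{-m})\,dr\le C^m\int_0^\infty r^{3/2}\min\{1,(z_0/r)^3\}\,dr\le C^mz_0^{5/2}.\qquad∎$$

### B.3 Replacement with an adaptive smoothing scale

We prove that if $\|q(X)\|_2=1$, then
$$\mathbb P(q(X)\le0)\le\mathbb P(q(Z)\le0)+C\sqrt m\,\varepsilon^{1/m}.\tag{4}$$
Since $q(Z)$ has no atoms, applying (4) also to $-q$ gives the two-sided bound. Theorem 1 then follows on applying it to $(q-\mathbb Eq(X)-t\sigma)/(\sigma\sqrt{1+t^2})$ and using Lemma 8(ii).

**The order and the scales.** Let $\kappa_1,\dots,\kappa_n$ be i.i.d. and independent of $(X,Z)$, with $\mathbb P(\kappa_i=k)=2^{-k}$ for $k\ge1$. List the indices as $\pi(1),\dots,\pi(n)$ in order of increasing $\kappa_i$, breaking ties by index. Let $n_k=\#\{i:\kappa_i\le k\}$.

Let $W^j$ have the $X$-vectors in positions $\pi(1),\dots,\pi(j)$ and the $Z$-vectors elsewhere. Let $\mathcal F_j=\sigma(\kappa,X_{\pi(1)},\dots,X_{\pi(j)})$. Fix $\delta\ge\varepsilon$ and define
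$$N_j^2=\mathbb E[q(X)^2\mid\mathcal F_j]=\mathbb E[q(W^j)^2\mid\mathcal F_j],\qquad\rho_j=\min\{1,(\delta/N_j)^{1/m}\},$$
$$a_j=\mathbb E\big[|D_{\pi(j)}q(W^j)|^\nu\mid\mathcal F_{j-1}\big],\qquad\delta_j^\nu=\delta^\nu+a_1+\dots+a_j,\qquad b_j=(\delta_j/\delta)^{1/m}.$$
Note that $\delta_j$ is $\mathcal F_{j-1}$-measurable. Fix a smooth nonincreasing $h$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

**One step.** We claim that
$$\mathbb E\big[h(q(W^j)/\delta_j)-h(q(W^{j-1})/\delta_{j-1})\mid\mathcal F_{j-1}\big]\le C^m\rho_{j-1}(b_j-b_{j-1}).\tag{5}$$
Condition on $\mathcal F_{j-1}$ throughout its proof.

First change the scale. We have
$$h(x/\delta_j)-h(x/\delta_{j-1})\le C\int_{\delta_{j-1}}^{\delta_j}\mathbb I\{|x|\le r\}\,\frac{dr}r .$$
By Proposition 2, $\mathbb P(|q(W^{j-1})|\le r)\le C\sqrt m\,\rho_{j-1}(r/\delta)^{1/m}$ for $r\ge\delta$. The change of scale therefore costs at most $Cm^{3/2}\rho_{j-1}(b_j-b_{j-1})$.

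Next change the vector. With $i=\pi(j)$, write
$$q(W^j)=Q+\langle g,X_i\rangle,\qquad q(W^{j-1})=Q+\langle g,Z_i\rangle,$$
where $Q$ and $g$ are polynomials in the later Gaussian vectors. Let $R(x,y)$ be the remainder in the second-order Taylor expansion of $h((x+y)/\delta_j)$ about $y=0$. Then
$$|R(x,y)|\le C\,(|y|/\delta_j)^\nu\sum_{l\ge0}4^{-l}\,\mathbb I\{|x|\le2^{l+1}\delta_j\}.$$
Indeed, $|R|\le C(|y|/\delta_j)^\nu$ always holds, and this covers $|x|\le2\delta_j$. If $2^l\delta_j<|x|\le2^{l+1}\delta_j$ with $l\ge1$, the derivative terms vanish. In that case $|R|\le1$, and $R=0$ unless $|y|\ge2^{l-1}\delta_j$.

The Taylor terms up to order two have the same expectation for $X_i$ and $Z_i$. To bound the remainders, apply Lemma 7(ii) conditionally on $X_i$, respectively $Z_i$, and use (2). The cost of changing the vector is at most
$$C^ma_j\delta_j^{-\nu}\min\{1,(\delta_j/\|Q\|_2)^{1/m}\}.$$
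Since $\|Q\|_2^2\ge N_{j-1}^2-a_j^{2/\nu}\ge N_{j-1}^2-\delta_j^2$, the minimum is at most $2b_j\rho_{j-1}$. Concavity of $y\mapsto y^{1/(\nu m)}$ gives $a_j\delta_j^{-\nu}b_j\le\nu m(b_j-b_{j-1})$. This proves (5).

**Summation.** Let $y_k=\delta^{-\nu}\sum_{n_{k-1}<j\le n_k}a_j$. By Lemma 8(i), applied conditionally on $\kappa$,
$$\mathbb Ey_k\le C^m2^{-k}(\varepsilon/\delta)^\nu .$$
By concavity,
$$b_{n_k}-b_{n_{k-1}}\le(1+y_k)^{1/(\nu m)}-1\le y_k^{3/5}.$$

The sequence $N_j^2$ is a martingale. Hence $(1+N_j^2/\delta^2)^{-1/(2m)}$ is a submartingale, and it is within a factor $2$ of $\rho_j$. Doob's inequality and Lemma 9 with $p=2^{-k}$ give
$$\Big\|\max_{j\le n_k}\rho_j\Big\|_{5/2}\le C\|\rho_{n_k}\|_{5/2}\le C^m2^{k/2}\delta^{1/m}.$$
Sum (5) block by block, using Hölder's inequality with exponents $5/2$ and $5/3$:
$$\mathbb P(q(X)\le0)\le\mathbb Eh(q(X)/\delta_n)\le\mathbb Eh(q(Z)/\delta)+C^m\delta^{1/m}(\varepsilon/\delta)^{3\nu/5}\sum_{k\ge1}2^{k/2-3k/5}.$$
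Choose $\delta=C_1^m\varepsilon$ with $C_1$ a large absolute constant, so that the last term is at most $\delta^{1/m}$. By Proposition 2, $\mathbb Eh(q(Z)/\delta)\le\mathbb P(q(Z)\le0)+C\sqrt m\,\delta^{1/m}$. Since $\delta^{1/m}=C_1\varepsilon^{1/m}$, this proves (4). ∎

## C Proof of Theorem 3: The lower bound

Let $G,G'$ be independent standard normal variables, let $\mu_j=\mathbb EG^j$, and put $\kappa=\min\{1,\lambda\sqrt{m!}/2\}$. With $e_k$ the $k$-th elementary symmetric polynomial, define
$$q(x_0,\dots,x_N)=\kappa x_0+\sum_{k=0}^m\binom mk\mu_{m-k}\,k!\,N^{-k/2}e_k(x_1,\dots,x_N).$$

For both Rademacher and Gaussian inputs, the normalised power sums $N^{-r/2}\sum_{i=1}^Nx_i^r$, $r=1,2,3,\dots$, converge jointly in law to $G,1,0,\dots$. By Newton's identities, the variables $k!N^{-k/2}e_k$ converge jointly to the monic Hermite polynomials $H_k(G)$. Since $\sum_k\binom mk\mu_{m-k}H_k(x)=x^m$, as $N\to\infty$ we obtain
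$$q(X)\xrightarrow{d}G^m+\kappa X_0,\qquad q(Z)\xrightarrow{d}G^m+\kappa G'.$$
Neither limit has atoms.

The term $k=m$ shows that $\liminf\sigma^2\ge m!$. The variable $x_0$ has influence $M_{\nu;0}=\kappa$. By (T5), every other variable has $L_\nu$ influence $O_m(N^{-1/2})$. Hence $L_\nu\le\lambda^\nu$ and $\tau\le\lambda^2$ for large $N$.

For $0<\eta\le1$, let $I=[\kappa-\eta\kappa,\kappa+\eta\kappa]$. Since $m\ge2$,
$$\mathbb P(G^m+\kappa X_0\in I)\ge\tfrac12\,\mathbb P\big(|G|\le(\eta\kappa)^{1/m}\big)\ge c\sqrt\eta\,\kappa^{1/m}.$$
Conditioning on $G$ gives
$$\mathbb P(G^m+\kappa G'\in I)\le C\eta\,\mathbb Ee^{-G^{2m}/(4\kappa^2)}\le C\eta\,\kappa^{1/m}\int_{\mathbb R}e^{-u^{2m}/4}\,du\le C\eta\,\kappa^{1/m}.$$
Taking $\eta$ to be a small absolute constant, we get $d_K(q(X),q(Z))\ge c\kappa^{1/m}$ for large $N$. Finally, $\kappa^{1/m}\ge c\min\{1,\sqrt m\,\lambda^{1/m}\}$ because $m!\ge(m/e)^m$. ∎

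## D Proof of Theorem 4: The maximal influence

The idea is that a large Lindeberg error requires many sizeable partial derivatives. These supply a direction in which the polynomial is almost linear, and we integrate by parts in that direction.

Normalise $\sigma=1$ and put $\tau_i=\mathbb E|\nabla_iq(X)|^2$, so that $\max_i\tau_i=\tau\le1$ and $\sum_i\tau_i\le m$. Let $k=4$ if the third moments vanish and $k=3$ otherwise, so that $\alpha=(k-2)/k$. With $C_0$ a large absolute constant chosen below, set
$$\ell=\log(e/\tau),\qquad\Lambda=(C_0K\ell)^{2m},\qquad\delta=\Lambda^7\tau^\alpha,\qquad\eta=\tau^{k/2-1}\delta^{-k/2}=\Lambda^{-7k/2}.$$
Chebyshev's inequality gives $\mathcal Q(\delta)\ge c\min\{1,\delta\}$. We may therefore assume $\delta\le1$, and then $\Lambda^7\le\tau^{-1/2}$.

Under Assumption 1, successive conditioning and Minkowski's inequality give $\|f_S\|_r\le(Kr)^{|S|}\|f_S\|_2$ for the Hoeffding components of a multilinear polynomial $f$ of degree at most $m$. By (T5),
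$$\|f\|_r\le(Kr^{3/2})^m\|f\|_2,\qquad r\ge2.\tag{6}$$
By Minkowski's inequality, this extends to vector-valued $f$. With $CK$ in place of $K$, it also holds when independent standard Gaussian coordinates are appended to the $X_i$.

### D.1 Interpolation

Let $Y=Y_s=\sqrt sX+\sqrt{1-s}\,Z$, and define
$$\omega=\sup_{s,t}\mathbb P(|q(Y_s)-t|\le2\delta).$$
Fix $t$, and take $h$ between the indicators of $(-\infty,t]$ and $(-\infty,t+\delta]$, with $|h^{(r)}|\le C\delta^{-r}$ for $r\le4$. Put
$$\phi(s)=\mathbb Eh(q(Y_s)),\qquad g_i=\nabla_iq(Y),\qquad\xi_i=\langle g_i,X_i\rangle .$$
Gaussian integration by parts gives, for $0<s<1$,
$$\phi'(s)=\tfrac12\sum_i\mathbb E\big[s^{-1/2}\xi_i\,h'(q(Y))-|g_i|^2h''(q(Y))\big].$$
Both $g_i$ and $q(Y)-\sqrt s\,\xi_i$ are independent of $X_i$. Expand $h'$ and $h''$ about the latter point. The terms with derivatives of order less than $k$ cancel in expectation, and the integral remainders give
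$$|\phi'(s)|\le\sup\sum_i\big|\mathbb E[w_i\,h^{(k)}(P_i)]\big|,\qquad P_i=q(Y)-\theta\sqrt s\,\xi_i.\tag{7}$$
The supremum is over $\theta\in[0,1]$ and the two choices $w_i=\xi_i^k$ and $w_i=|g_i|^2\xi_i^{k-2}$. We now fix $s$, $\theta$ and one of these choices.

Let $H=\{i:\tau_i\ge\tau^6\}$, so that $|H|\le m\tau^{-6}$. By (6), the indices outside $H$ contribute at most $C\Lambda^2\delta^{-k}m\tau^{3(k-2)}\le\tau$ to (7).

### D.2 Levels and a good event

Realise $\sqrt{1-s}\,Z$ as $B_{1-s}$, where $B$ is a Brownian motion independent of $X$. Let $p_j=2^{-j}(1-s)$. Let $J$ be the least $j\ge0$ with $p_j\le\delta$, so that $J\le C\ell$. Put
$$Y^j=\sqrt sX+B_{1-s-p_j},\qquad a_i^j=\nabla_iq(Y^j).$$
Let $\mathcal G_j$ be generated by $X$ and by $B$ up to time $1-s-p_j$. Then $Y=Y^j+\sqrt{p_j}\,Z^j$, where $Z^j$ is standard Gaussian and independent of $\mathcal G_j$.

For $0\le j\le J$, let $I_j$ consist of those $i\in H$ for which $j$ is the first index with
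$$|a_i^j|\ge8\Lambda\sqrt{p_j\tau_i}.$$
Let $I_\infty$ be the rest of $H$. If $I_j\neq\emptyset$, let $a^j$ be the vector with blocks $a_i^j$ for $i\in I_j$ and zeros elsewhere, and set
$$u^j=a^j/|a^j|,\qquad v_j=\sqrt{p_j}\,|a^j|,\qquad\gamma_j=\langle u^j,Z^j\rangle .$$
The objects $I_j$, $u^j$ and $v_j$ are $\mathcal G_j$-measurable. Given $\mathcal G_j$, the variable $\gamma_j$ is standard normal and independent of the component of $Z^j$ orthogonal to $u^j$.

We regard $g_i$ and $\xi_i$ as functions of $Y$ with $X$ held fixed, and use Euclidean norms for tensors. Let $\Omega$ be the event that, for all $i\in H$, $j\le J$ and $1\le r\le3$,
$$|g_i|,\ |\nabla^rg_i|,\ |\nabla^r\xi_i|\le\Lambda\sqrt{\tau_i},\qquad|g_i-a_i^j|\le\Lambda\sqrt{p_j\tau_i},\qquad|\xi_i|\le\Lambda|g_i|,\qquad|\gamma_j|\le\Lambda .$$
The first three quantities have second moments at most $m^3\tau_i$, and $\mathbb E|g_i-a_i^j|^2\le mp_j\tau_i$. Apply Markov's inequality with moments of order a large multiple of $\ell$. For these four quantities use (6); for $\xi_i$ use Assumption 1 conditionally on $g_i$; for $\gamma_j$ use normality. A union bound then gives $\mathbb P(\Omega^c)\le\tau^R$ for any prescribed $R$, provided $C_0$ is large in terms of $R$.

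Every integrand below is bounded by a sum of boundedly many products, each with boundedly many factors. The factors are $\delta^{-1}$, $|\gamma_j|$, $|g_i|$, $|\xi_i|$, and derivatives of $q$, $g_i$ or $\xi_i$ of order one to three. By (6), each integrand has $L_2$ norm at most $\tau^{-C}$, with $C$ independent of $C_0$. Fix $R$ large. By the Cauchy–Schwarz inequality, all contributions from $\Omega^c$, summed over $i\in H$ and $j\le J$, are then at most $\tau$. We omit them until (10).

Let $A=\{|q(Y)-t|\le2\delta\}$. On $\Omega$ we have $|P_i-q(Y)|\le\Lambda^2\sqrt\tau\le\delta$. Hence
$$|h^{(r)}(P_i)|\le C\delta^{-r}\,\mathbb I_A\quad(1\le r\le4),\qquad|w_i|\le\Lambda^4|g_i|^k.\tag{8}$$

### D.3 Integration by parts at one level

Fix $j\le J$ and $i\in I_j$, and drop the index $j$ from $a,u,v,p,\gamma$. Let $\partial=\sqrt p\,\langle u,\nabla\rangle$, which is differentiation with respect to $\gamma$.

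On $\Omega$, the definition of $I_j$ gives, for all $l\in I_j$ and $1\le r\le3$,
$$|g_l-a_l|,\ |\partial^rg_l|,\ |\partial^r\xi_l|\le|a_l|/8 .$$
In particular,
$$|w_i|+|\partial w_i|+|\partial^2w_i|\le C\Lambda^4|a_i|^k.$$
We have $\partial q(Y)=\sqrt p\sum_{l\in I_j}\langle u_l,g_l\rangle$ and $\sqrt p\sum_l|u_l||a_l|=v$. It follows that on $\Omega$,
$$|\partial q(Y)-v|,\ |\partial^2q(Y)|,\ |\partial^3q(Y)|\le v/8 .$$

Suppose $v\ge\delta$, which is a $\mathcal G_j$-measurable event. On $\Omega$ we then also have $|\partial^r\xi_i|\le\Lambda\sqrt\tau\le v/8$. So $\rho=v^{-1}\partial P_i-1$ satisfies $|\rho|,|\partial\rho|,|\partial^2\rho|\le1/4$ on $\Omega$.

Fix a smooth compactly supported $\psi$ with $\psi(x)=1/(1+x)$ for $|x|\le1/2$, and define
$$\mathcal Tw=v^{-1}(\gamma-\partial)\big(\psi(\rho)w\big).$$
For smooth $F$ and $w$ of polynomial growth, with derivatives of polynomial growth, integration by parts in $\gamma$ gives
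$$\mathbb E[wF'(P_i)\mid\mathcal G_j]=\mathbb E[(\mathcal Tw)F(P_i)\mid\mathcal G_j]+\mathbb E\big[w\,\big(1-(1+\rho)\psi(\rho)\big)F'(P_i)\mid\mathcal G_j\big].$$
The last integrand vanishes on $\Omega$. Applying the identity twice therefore replaces $w_ih^{(k)}(P_i)$ by $(\mathcal T^2w_i)\,h^{(k-2)}(P_i)$. By (8), on $\Omega$ this is at most
$$C\Lambda^6\,\delta^{2-k}\,v^{-2}|a_i|^k\,\mathbb I_A\tag{9}$$
in absolute value.

If $v<\delta$, then (8) bounds $|w_ih^{(k)}(P_i)|$ by (9) directly.

### D.4 Summation

*Levels $1\le j\le J$.* An index $i\in I_j$ failed the test at level $j-1$. On $\Omega$, comparing $a_i^j$ and $a_i^{j-1}$ with $g_i$ gives $|a_i^j|\le14\Lambda\sqrt{p_j\tau}$. Since $\sum_{i\in I_j}|a_i^j|^2=v_j^2/p_j$ and $p_j\ge\delta/2$,
$$v_j^{-2}\sum_{i\in I_j}|a_i^j|^k\le C\Lambda^2\tau^{k/2-1}p_j^{k/2-2}\le C\Lambda^2\tau^{k/2-1}\delta^{k/2-2}.$$
By (9), each such level contributes at most $C\Lambda^8\eta\omega$ to (7).

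*Level $0$.* Here $|a_i^0|\le2\Lambda\sqrt\tau$ on $\Omega$. The same computation gives the contribution $C\Lambda^8\eta\omega/(1-s)$.

*The set $I_\infty$.* Here $|g_i|\le9\Lambda\sqrt{\delta\tau_i}$ on $\Omega$. By (8) and $\sum_i\tau_i^{k/2}\le m\tau^{k/2-1}$, the contribution is at most $Cm\Lambda^8\eta\omega$.

*The range $1-s\le\delta^2$.* In this range we do not use the levels. Instead, (8) and $|g_i|\le\Lambda\sqrt{\tau_i}$ bound the contribution of all of $H$ by $Cm\Lambda^8\eta\omega\delta^{-2}$.

Altogether,
$$|\phi'(s)|\le Cm\Lambda^8\eta\,\omega\,\big(\ell+\min\{(1-s)^{-1},\delta^{-2}\}\big)+C\tau.\tag{10}$$
Since $\eta\le\Lambda^{-10}$, for $C_0$ large we obtain
$$\int_0^1|\phi'(s)|\,ds\le Cm\ell\Lambda^{-2}\omega+C\tau\le\omega/4+C\tau .$$

Let $\Delta=\sup_sd_K(q(Y_s),q(Z))$. The last bound holds for every $t$, so
$$\Delta\le\mathcal Q(\delta)+\omega/4+C\tau .$$
On the other hand, $\omega\le2\mathcal Q(\delta)+2\Delta$. Hence $\Delta\le3\mathcal Q(\delta)+C\tau\le C\mathcal Q(\delta)$, which is the first assertion.

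For the second assertion, Proposition 2 gives
$$\mathcal Q(\delta)\le C\sqrt m\,(K\ell)^{14}\tau^{\alpha/m}.$$
This suffices when $m\le\ell$. When $m>\ell$, we have $\tau^{\alpha/m}\ge e^{-1/2}$ and the assertion is trivial. ∎
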